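\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\arabic{enumi})}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Failure of the semigroup property and of convergence for the Almgren--Taylor--Wang scheme}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study flat mean curvature flows, that is, subsequential limits of the variational scheme of Almgren--Taylor--Wang and Luckhaus--Sturzenhecker. We show that they do not have the semigroup property. There is a bounded set of finite perimeter in $\R^3$, smooth except at one point, for which the scheme converges, while every flat flow restarted from a certain time slice of the limit departs from that limit immediately. We also show that De Giorgi's minimizing movement need not exist. For a planar set made of two Lipschitz domains that touch at one point, the area of the approximations oscillates as the time step tends to zero, for every choice of the discrete minimizers.
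\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

This paper concerns the time discretization of mean curvature flow introduced by Almgren, Taylor and Wang \cite{ATW} and by Luckhaus and Sturzenhecker \cite{LS}.

Let $n\geq2$, let $E_0\subset\R^n$ be a bounded set of finite perimeter and let $h>0$ be a time step. One puts $E^0=E_0$ and chooses $E^{k+1}$ as a minimizer of
\begin{equation}\label{scheme}
E\mapsto P(E)+\frac1h\int_{E\triangle E^k}\dist(x,\partial E^k)\,dx\,,
\end{equation}
where $P$ is the perimeter. We call $E_h(t):=E^{\lfloor t/h\rfloor}$ a \emph{discrete flow}. A family $(E(t))_{t\geq0}$ is a \emph{flat flow} starting from $E_0$ if there are discrete flows with steps $h_j\to0$ such that $|E_{h_j}(t)\triangle E(t)|\to0$ for every $t$. It is a \emph{minimizing movement} in the sense of De Giorgi \cite{DG} if the discrete flows can be chosen so that this holds for $h\to0$, without passing to a sequence.

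Flat flows exist for all times \cite{ATW,LS}. Their definition raises two basic questions.
\begin{enumerate}
\item[(Q1)] Do flat flows have the semigroup property? That is, if $E(\cdot)$ is a flat flow and $s>0$, is $E(s+\cdot)$ a flat flow starting from $E(s)$?
\item[(Q2)] Does every initial set have a minimizing movement?
\end{enumerate}
The known results give positive answers under additional assumptions. Flat flows agree with the smooth flow as long as the latter exists \cite{ATW}. The scheme converges for convex and for strictly mean convex sets \cite{CC,DPL}, and more generally whenever the level set flow does not fatten \cite{Ch,EGI,CMP}. For recent work on general flat flows we refer to \cite{DGS}. It is also well known that \eqref{scheme} can have several minimizers, for instance for a symmetric cross. This answers neither question, because a consistent choice of minimizers could still converge and define a semigroup. To our knowledge, both questions have remained open in general.

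We show that both answers are negative. In Theorem \ref{thm:semigroup} we construct a set in $\R^3$ that has exactly one flat flow $E(\cdot)$, and a time $T$ such that no flat flow starting from $E(T)$ agrees with $E(T+\cdot)$ at any small positive time. Consequently it is not even possible to select one flat flow for each initial set so as to obtain a semigroup. In Theorem \ref{thm:plane} we construct a set in $\R^2$ such that, for all small $t>0$ and however the minimizers are chosen,
\begin{equation*}
\liminf_{h\to0}|E_h(t)|=|E_0|-4\pi t\,,\qquad \limsup_{h\to0}|E_h(t)|=|E_0|-2\pi t\,.
\end{equation*}
In both examples the initial boundary is smooth except at a single point.

The proofs rest on the fact that the scheme closes gaps much thinner than $\sqrt h$. For tangent discs and the flow with a forcing term, the formation of a neck was proved in \cite{FJM}. We need a scale invariant statement, valid for wedges and up to times independent of $h$, and we prove it in Section \ref{sec:merge}. We then apply it on a rapidly decreasing sequence of scales. This is a familiar way to produce oscillations; see \cite{CCS} for vanishing diffusion limits, and \cite{LNRV} for a superposition of building blocks of finite lifetime in the parabolic obstacle problem.

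Section \ref{sec:plane} contains the planar example. Section \ref{sec:semigroup} contains the counterexample to the semigroup property. It uses conical singularities of the kind constructed by Ilmanen and White \cite{IW} and by Ketover \cite{Ke}, together with a theorem of Lee and Zhao \cite{LZ}.

\subsection{Preliminaries}

We write $x=(x',x_n)$, denote open balls by $B_r(z)$ and $B_r=B_r(0)$, and denote the open $\sigma$-neighborhood of a set $A$ by $N_\sigma(A)$.

Let $\A$ be the class of open sets $F\subset\R^n$ that equal the interior of their closure and whose boundary is compact and Lebesgue null. For such sets $\partial F$ is the support of $D\chi_F$, so the distance in \eqref{scheme} is unambiguous. The class is preserved by $F\mapsto F^c:=\R^n\setminus\overline F$, and one of the sets $F$, $F^c$ is bounded. If $E^k\in\A$, then \eqref{scheme} has minimizers, and by the density estimates each of them has a representative in $\A$ \cite{ATW,LS}. We always use this representative. The sets $\emptyset$ and $\R^n$ are kept fixed.

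The scheme is invariant under isometries, under $F\mapsto F^c$, and under the scaling $x\mapsto\lambda x$, $h\mapsto\lambda^2h$. Any two discrete flows with the same step satisfy the comparison principle \cite{Ch,CMP}: for $\sigma>0$,
\begin{equation}\label{comparison}
N_\sigma(F^0)\subset E^0\quad\Longrightarrow\quad N_\sigma(F^k)\subset E^k\quad\text{for all }k\,.
\end{equation}
If $E^0=B_\rho$ and $n(n+1)h<\rho^2$, then symmetrization shows that $E^1=B_{\rho'}$, where $\rho'\geq\rho/2$ is the larger root of $\rho'(\rho-\rho')=(n-1)h$. In particular $\rho^2-\rho'^2\leq3nh$. Iterating and using \eqref{comparison}, we find for every discrete flow that
\begin{equation}\label{balls}
B_\rho(z)\subset E^0,\quad kh\leq\frac{\rho^2}{6n^2}\quad\Longrightarrow\quad B_{\rho-3nkh/\rho}(z)\subset E^k\,.
\end{equation}

Next we recall the level set flow \cite{ES,CGG}. All sets to which we apply it have compact boundary. Let $u_0$ be continuous and constant outside a compact set, and let $u$ be the viscosity solution of
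\begin{equation}\label{levelset}
\partial_tu=\Delta u-\frac{\nabla u\cdot D^2u\,\nabla u}{|\nabla u|^2}\,,\qquad u(\cdot,0)=u_0\,.
\end{equation}
The flows of the closed set $A=\{u_0\geq0\}$ and of the open set $U=\{u_0>0\}$ are
\begin{equation*}
\Phi_t(A):=\{u(\cdot,t)\geq0\}\,,\qquad\Phi_t(U):=\{u(\cdot,t)>0\}\,.
\end{equation*}
They do not depend on the choice of $u_0$. The maps $\Phi_t$ form a monotone semigroup, commute with taking complements, and agree with the smooth flow while it exists. We will also use the following standard properties, see \cite{ES,HW}.
\begin{enumerate}
\item[(L1)] If $U$ is open and $Z\subset\Phi_t(U)$ is closed with compact boundary, then $Z\subset\Phi_t(A)$ for some closed $A\subset U$. If $A$ is closed, then $\Phi_t(\overline{N_\sigma(A)})$ decreases to $\Phi_t(A)$ as $\sigma\downarrow0$.
\item[(L2)] The flows of two disjoint closed sets stay disjoint, and the flow of their union is the union of their flows.
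\item[(L3)] Let $A$ be closed and let $S_t$, $0\leq t\leq\bar t$, be a smooth mean curvature flow of compact hypersurfaces with boundary. If $S_0\cap A=\emptyset$ and $\partial S_t\cap\Phi_t(A)=\emptyset$ for all $t$, then $S_t\cap\Phi_t(A)=\emptyset$ for all $t$.
\end{enumerate}

The scheme and the level set flow are linked by the following convergence theorem \cite[Section 6]{CMP}, see also \cite{Ch,EGI}. Let $F^k_\lambda$ be obtained from $\{u_0\geq\lambda\}$ by taking the largest minimizer in each step. Then
\begin{equation}\label{convergence}
u_h(x,t):=\sup\big\{\lambda: x\in F_\lambda^{\lfloor t/h\rfloor}\big\}\to u(x,t)\quad\text{as }h\to0\,,
\end{equation}
uniformly in $x$ and on bounded time intervals. We use it in the following form.

\begin{lemma}\label{lem:barrier}
Let $A$ be closed with compact boundary and let $\sigma,\bar t>0$. There is $h_0>0$ such that for every discrete flow with $h\leq h_0$ and every $s\geq0$
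\begin{equation*}
N_{2\sigma}(A)\subset E_h(s)\quad\Longrightarrow\quad N_\sigma(\Phi_t(A))\subset E_h(s+t)\quad\text{for }0\leq t\leq\bar t\,.
\end{equation*}
\end{lemma}

\begin{proof}
Take $u_0=(3\sigma-\dist(\cdot,A))_+$. The function $u(\cdot,t)$ is $1$-Lipschitz and equals $3\sigma$ on $\Phi_t(A)$. Hence it exceeds $2\sigma$ on $N_\sigma(\Phi_t(A))$. The number $k$ of steps between $E_h(s)$ and $E_h(s+t)$ satisfies $|kh-t|\leq h$. For small $h$, \eqref{convergence} therefore gives $N_\sigma(\Phi_t(A))\subset F^k_{3\sigma/2}$. The latter set lies in $E_h(s+t)$ by \eqref{comparison}.
\end{proof}

Together with (L1) this has the following consequence. If $U$ is open and $Z\subset\Phi_t(U)$ is closed with compact boundary, then there is $h_0=h_0(U,Z,t)>0$ such that
\begin{equation}\label{inner}
h\leq h_0,\quad U\subset E^0\quad\Longrightarrow\quad Z\subset E_h(t)\,.
\end{equation}

\section{A merging result for nearly touching sets}\label{sec:merge}

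We show here that if the complement of the initial set is pinched in a thin wedge, then the scheme creates a neck that grows at the parabolic rate.

\begin{theorem}\label{thm:merge}
There is $\delta=\delta(n)\in(0,\frac12]$ with the following property. Let $r,h>0$ and let $E_h$ be a discrete flow with
\begin{equation}\label{wedge}
\big\{x\in B_r: |x_n|>\delta\big(|x|+\sqrt h\big)\big\}\subset E^0\,.
\end{equation}
Then $B_{3\sqrt t}\subset E_h(t)$ for all $h\leq t\leq\delta r^2$.
\end{theorem}

We prove this after three lemmas.

\subsection{Formation and growth of a neck}

The gap first has to remain thin on the parabolic scale.

\begin{lemma}\label{lem:flat}
Let $R\geq1$ and $0<\eta\leq1$. If $\delta$ is small, depending on $n,R,\eta$, then \eqref{wedge} implies
\begin{equation*}
\big\{|x|<R\sqrt{kh},\ |x_n|>\eta\sqrt{kh}\big\}\subset E^k\qquad\text{for }1\leq k\leq\delta r^2/h\,.
\end{equation*}
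\end{lemma}

\begin{proof}
By scaling we may assume $kh=1$, so that $h\leq1$ and $r\geq\delta^{-1/2}$. Let $|x|<R$ and, say, $x_n>\eta$. Put $\rho=7n/\eta$ and $z=x+(\rho-\frac\eta2)e_n$. Then
\begin{equation*}
B_\rho(z)\subset\{y: y_n>\eta/2,\ |y|<R+2\rho\}\,,
\end{equation*}
and for small $\delta$ this set lies in $E^0$. Since $3n/\rho<\eta/2$, estimate \eqref{balls} gives $x\in E^k$.
\end{proof}

A single step now closes the central part of the gap.

\begin{lemma}\label{lem:first}
Let $L\geq1$. If $\delta$ is small, depending on $n,L$, then \eqref{wedge} and $h\leq\delta r^2$ imply $B_{L\sqrt h}\subset E^1$.
\end{lemma}

\begin{proof}
We may assume $h=1$. For small $\delta$, every point of $B_{L+1}$ has distance at most $1$ from $E^0$. Suppose that $x\in B_L\setminus E^1$. Then $m(s):=|B_s(x)\setminus E^1|$ is positive for all $s>0$. Comparing $E^1$ with $E^1\cup B_s(x)$ in \eqref{scheme} and using the isoperimetric inequality, we get for almost all $s\leq1$
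\begin{equation*}
n\omega_n^{1/n}m(s)^{1-1/n}\leq P\big(B_s(x)\setminus E^1\big)\leq2m'(s)+m(s)\,,
\end{equation*}
where $\omega_n=|B_1|$. As $m\leq\omega_n^{1/n}m^{1-1/n}$, integration yields $m(1)\geq4^{-n}\omega_n$.

Now fix $\eta$ with $2\eta\,\omega_{n-1}<4^{-n}\omega_n$. For small $\delta$, Lemma \ref{lem:flat} with $R=L+1$ shows that $B_1(x)\setminus E^1\subset\{|y_n|\leq\eta\}$. Hence $m(1)\leq2\eta\,\omega_{n-1}$, a contradiction.
\end{proof}

The last lemma says that a neck in a thin gap widens. It is a quantitative form of the observation in \cite[Section 8]{ES} that a hypersurface with a hole vanishes instantly under the level set flow. The function $\Gamma$ in its proof is the usual barrier from proofs of the parabolic Harnack inequality.

\begin{lemma}\label{lem:growth}
There are $\mu,h_0\in(0,1)$, depending only on $n$, such that every discrete flow with $h\leq h_0$ and
\begin{equation*}
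V:=B_1\cup\{|x|<2/\mu,\ |x_n|>\mu/2\}\subset E^0
\end{equation*}
satisfies $B_{10}\subset E_h(t)$ for $1\leq t\leq2$.
\end{lemma}

\begin{proof}
For $0\leq t\leq2$ let
\begin{equation*}
q=\tfrac14+100t-|x'|^2,\qquad\Gamma=e^{-\kappa t}q_+^3,\qquad\kappa=(312+6n)^2\,.
\end{equation*}
Let $\nu$ be a unit vector with $|\nu'|^2\leq\frac12$. Where $q\geq0$ we compute, using $|x'|^2\geq\frac14-q$,
\begin{align}
\Delta\Gamma-\nu\cdot D^2\Gamma\,\nu-\partial_t\Gamma
&\geq e^{-\kappa t}\big(12q|x'|^2-6nq^2-300q^2+\kappa q^3\big)\notag\\
&\geq e^{-\kappa t}q\big(3-(312+6n)q+\kappa q^2\big)\geq0\,.\label{gamma}
\end{align}
Fix $a\in(0,1)$ with $a|\nabla\Gamma|\leq\frac14$ and define
\begin{equation*}
v(x,t)=x_n+a\Gamma(x',t)-\mu\big(1+|x|^2+2(n-1)t\big)\,.
\end{equation*}

We claim that for small $\mu$ this is a classical subsolution of \eqref{levelset} in $\{v\leq1\}$, with $\nabla v\neq0$. Where $q<0$ we have $\nabla'v=-2\mu x'\neq0$, and the equation holds with equality. Where $q\geq0$ and $v\leq1$ we have $|x'|^2\leq201$. For small $\mu$ this gives $|\nabla'v|\leq\frac12$ and $x_n-\mu x_n^2\leq2$, and therefore
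\begin{equation*}
(\partial_nv)^2=1-4\mu(x_n-\mu x_n^2)\geq\tfrac14\,.
\end{equation*}
Thus \eqref{gamma} applies with $\nu=\nabla v/|\nabla v|$, and the claim follows.

Let $A=\{v(\cdot,0)\geq0\}$. The truncation of $v$ at the levels $\pm\frac12$ is a viscosity subsolution, so $\{v(\cdot,t)\geq0\}\subset\Phi_t(A)$. We have $q\geq\frac14$ on $B_{10}\times[1,2]$. After decreasing $\mu$ we thus obtain
\begin{equation*}
B_{10}\cap\{x_n\geq0\}\subset\Phi_t(A)\qquad\text{for }1\leq t\leq2\,.
\end{equation*}
Every $x\in A$ satisfies $\mu|x|^2\leq|x|+1$, hence $|x|<2/\mu$. If in addition $|x'|\geq\frac12$, then $x_n\geq\mu$. It follows that $A$ is a compact subset of $V$. We conclude by applying Lemma \ref{lem:barrier} to $A$ and to its mirror image in $\{x_n=0\}$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:merge}}

Take $\mu,h_0$ from Lemma \ref{lem:growth} and fix an integer $k_0$ with $\lfloor k_0/2\rfloor\geq1/h_0$. Choose $\delta$ so small that Lemma \ref{lem:flat} holds with $R=2/\mu$, $\eta=\mu/2$, and Lemma \ref{lem:first} holds with $L=10nk_0$. We show by induction that
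\begin{equation}\label{induction}
B_{5\sqrt{kh}}\subset E^k\qquad\text{for }1\leq k\leq\delta r^2/h\,.
\end{equation}
For $k\leq k_0$ this follows from Lemma \ref{lem:first} and \eqref{balls}.

Let $k>k_0$ and $j=\lfloor k/2\rfloor$. The sets $(jh)^{-1/2}E^{j+i}$, $i\geq0$, form a discrete flow with step $1/j\leq h_0$. Its initial set contains $V$, by the induction hypothesis and Lemma \ref{lem:flat}. Since $(k-j)/j\in[1,2]$, Lemma \ref{lem:growth} gives $B_{10\sqrt{jh}}\subset E^k$. As $4j\geq k$, this proves \eqref{induction}.

For $t\geq h$ and $k=\lfloor t/h\rfloor$ we have $3\sqrt t\leq3\sqrt{2kh}<5\sqrt{kh}$, and the theorem follows. \qed

\section{Oscillating discrete flows in the plane}\label{sec:plane}

In this section $n=2$, and we answer (Q2).

\begin{theorem}\label{thm:plane}
There is a set $E_0\subset\R^2$, the union of two bounded Lipschitz domains whose boundaries meet only at the origin and are smooth elsewhere, with the following property. For every choice of discrete flows $(E_h)_{h>0}$ starting from $E_0$ and all $0<t<|E_0|/(4\pi)$,
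\begin{equation}\label{oscillation}
\liminf_{h\to0}|E_h(t)|=|E_0|-4\pi t\,,\qquad\limsup_{h\to0}|E_h(t)|=|E_0|-2\pi t\,.
\end{equation}
In particular, no minimizing movement starts from $E_0$.
\end{theorem}

We will use the theorems of Gage--Hamilton and Grayson \cite{GH,Gr}. They state that a smooth Jordan domain remains one under the flow, and loses area at the rate $2\pi$, until it shrinks to a point.

A \emph{bow tie} is a set
\begin{equation*}
F=\{0<|x_1|<1,\ |x_2|<\varphi(|x_1|)\}\,,
\end{equation*}
where $\varphi$ is continuous on $[0,1]$, smooth and positive in $(0,1)$, vanishes at $0$, and equals $\sqrt{1-s}$ for $s$ near $1$. We extend $\varphi$ by zero. With $\delta$ from Theorem \ref{thm:merge}, we call $F$ \emph{wide} if $\varphi(s)=s/\delta$ near $0$, and \emph{narrow} if $\varphi(s)=\delta s$ near $0$. The scheme joins the two halves of a wide bow tie and separates those of a narrow one.

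\begin{lemma}\label{lem:bowtie}
Let $F$ be a wide or narrow bow tie and let $0<\theta<1$. There is $h_*>0$ such that every discrete flow with $h\leq h_*$ and $E^0\triangle F\subset B_{\delta\sqrt h}$ satisfies, for $\theta\leq t\leq1/\theta$,
\begin{align*}
|E_h(t)|&\geq|F|-\theta-2\pi t&&\text{if $F$ is wide,}\\
|E_h(t)|&\leq\big(|F|+\theta-4\pi t\big)_+&&\text{if $F$ is narrow.}
\end{align*}
\end{lemma}

\begin{proof}
Choose $r>0$ such that $F$ agrees with a cone in $B_r$. Below we first fix a small $\beta>0$, then a small $\tau\leq\min\{\delta r^2,\theta/(8\pi)\}$, and finally $h_*$.

Apply Lemma \ref{lem:barrier} to closed discs of radius $\frac32\sqrt\tau$, which survive beyond time $\tau$. It shows that for small $h$
\begin{equation}\label{far}
\{\dist(\cdot,F^c)>2\sqrt\tau\}\subset E_h(\tau)\,,\qquad\{\dist(\cdot,F)>2\sqrt\tau\}\subset E_h(\tau)^c\,.
\end{equation}

{\bf Case 1:} Let $F$ be wide. Then $E^0$ satisfies \eqref{wedge} with $x_1$ in place of $x_n$. By Theorem \ref{thm:merge} and \eqref{far},
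\begin{equation*}
U:=B_{3\sqrt\tau}\cup\{\dist(\cdot,F^c)>2\sqrt\tau\}\subset E_h(\tau)\,.
\end{equation*}
Choose $\beta$ so that the compact set
\begin{equation*}
Z=\{|x_1|\leq1-\beta,\ |x_2|\leq(\varphi(|x_1|)-\beta)_+\}\subset F\cup\{0\}
\end{equation*}
has area larger than $|F|-\theta$. Near the origin, $Z$ consists of points $(s,0)$, and these have distance at least $2|s|/\sqrt5$ from $F^c$. Hence $Z\subset U$ for small $\tau$.

Since $Z$ is the region between two graphs, there is a smooth Jordan domain $G$ with $Z\subset G$ and $\overline G\subset U$. For small $h$, Lemma \ref{lem:barrier} gives
\begin{equation*}
|E_h(t)|\geq|\Phi_{t-\tau}(\overline G)|\geq|F|-\theta-2\pi t\,.
\end{equation*}

{\bf Case 2:} Let $F$ be narrow. Now $(E^0)^c$ satisfies \eqref{wedge}, so
\begin{equation*}
E_h(\tau)\subset Z:=\{\dist(\cdot,F)\leq2\sqrt\tau\}\setminus B_{3\sqrt\tau}\,.
\end{equation*}
The set $\overline F$ meets the $x_2$-axis only at the origin, and $\dist((0,s),F)\geq2|s|/\sqrt5$ for small $s$. Thus, for small $\tau$, the compact set $Z$ lies in
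\begin{equation*}
\{0<|x_1|<1+\beta,\ |x_2|<\varphi(|x_1|)+\beta\}\,.
\end{equation*}
This open set has two congruent simply connected components, and its area is below $|F|+\theta/2$ for small $\beta$. We can therefore cover $Z$ by two congruent smooth Jordan domains $G^\pm$ with disjoint closures and total area below $|F|+\theta/2$.

We apply Lemma \ref{lem:barrier} to the flow $E_h^c$ and the set $\R^2\setminus(G^+\cup G^-)$. For small $h$ it gives
\begin{equation*}
|E_h(t)|\leq\big(|F|+\theta/2-4\pi(t-\tau)\big)_+\,,
\end{equation*}
and $4\pi\tau\leq\theta/2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:plane}]
We construct bow ties $F_j$, $j\geq2$, that are alternately wide and narrow, together with time steps $h_j\downarrow0$. Let $F_2$ be any wide bow tie. Given $F_j$, choose $h_j\leq1/j$, smaller than the previous steps, so that Lemma \ref{lem:bowtie} holds for $F_j$, $\theta=1/j$ and $h=h_j$. Then let $F_{j+1}$ be a bow tie of the other type with
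\begin{equation*}
F_{j+1}\triangle F_j\subset B_{\delta\sqrt{h_j}}\,.
\end{equation*}
We make the change in the region where $F_j$ is a cone, and let $\varphi(s)/s$ pass between $\delta$ and $1/\delta$ slowly as a function of $\log s$. In this way $\delta/2\leq\varphi'\leq2/\delta$ holds on a fixed interval to the right of $0$.

The sets $F_j$ converge to a bow tie $E_0$ with the stated regularity, and $E_0\triangle F_j\subset B_{\delta\sqrt{h_j}}$ for all $j$. Applying Lemma \ref{lem:bowtie} along even and along odd $j$, we obtain
\begin{equation*}
\limsup_{h\to0}|E_h(t)|\geq|E_0|-2\pi t\,,\qquad\liminf_{h\to0}|E_h(t)|\leq|E_0|-4\pi t\,.
\end{equation*}
The opposite inequalities follow from Lemma \ref{lem:barrier}. Indeed, $\overline{E_0}$ lies in a smooth Jordan domain of area arbitrarily close to $|E_0|$, and each half of $E_0$ is exhausted by smooth Jordan domains.
\end{proof}

\section{A flat flow without the semigroup property in three dimensions}\label{sec:semigroup}

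We now turn to (Q1). The following theorem is the main result of the paper.

\begin{theorem}\label{thm:semigroup}
There are $T,t_*>0$ and bounded open sets $E_0,\tilde E_0\subset\R^3$ of finite perimeter, each with a boundary that is smooth except at one point, such that the following holds.
\begin{enumerate}
\item The discrete flows starting from $E_0$ and from $\tilde E_0$ converge in $L^1$ at every time as $h\to0$. The limits $E(t)$ and $\tilde E(t)$ do not depend on the choice of minimizers.
\item Every flat flow $F(\cdot)$ starting from $E(T)$ satisfies
\begin{equation*}
|F(t)\triangle E(T+t)|>0\qquad\text{for all }0<t\leq t_*\,.
\end{equation*}
\item We have $E(t)=\tilde E(t)$ for $T/2\leq t\leq T$, and these sets form a smooth flow for $T/2\leq t<T$. However, $|E(T+t)\triangle\tilde E(T+t)|>0$ for all $0<t\leq t_*$.
\end{enumerate}
\end{theorem}

The proof has two ingredients. We first add to a smooth set a sequence of small balls. They do not affect its mean curvature flow, but they force the scheme to follow the largest possible evolution. We then choose a smooth set that develops a singularity at which the restarted scheme cannot follow this evolution.

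\subsection{Selection of the outer flow}

Throughout this subsection $n\geq2$ is arbitrary, and $\Omega\in\A$ has a smooth connected boundary with outer normal $\nu$. We allow $\Omega$ to be unbounded and write
\begin{equation*}
\Omega_t=\Phi_t(\Omega)\,,\qquad K_t=\Phi_t(\overline\Omega)\,.
\end{equation*}

\begin{proposition}\label{prop:outer}
Let $t_0>0$. There are open balls $D_j$, $j\in\N$, that converge to a point of $\partial\Omega$ and vanish under the flow before time $t_0$, with the following properties. The sets $\overline\Omega,\overline{D_1},\overline{D_2},\dots$ are pairwise disjoint, the set $E_0=\Omega\cup\bigcup_jD_j$ has finite perimeter, and for every choice of discrete flows starting from $E_0$
\begin{equation}\label{limit}
\Big|E_h(t)\triangle\Big(K_t\cup\bigcup_j\Phi_t(\overline{D_j})\Big)\Big|\to0\qquad\text{as }h\to0,\text{ for all }t>0\,.
\end{equation}
\end{proposition}

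We begin with the effect of one ball. It is essential that $h_*$ in the next lemma does not depend on the gap $\gamma$.

\begin{lemma}\label{lem:oneball}
Let $p\in\partial\Omega$, $\rho>0$ and $j\in\N$. There is $h_*>0$ such that, if $h\leq h_*$, $0\leq\gamma\leq\delta\sqrt h$ and
\begin{equation*}
\Omega\cup B_\rho\big(p+(\rho+\gamma)\nu(p)\big)\subset E^0\,,
\end{equation*}
then $K_t\subset E_h(t)$ for $1/j\leq t\leq j$.
\end{lemma}

\begin{proof}
We may assume $p=0$ and $\nu(p)=e_n$. Choose $r\leq2\delta\rho$ such that $\{x\in B_r: x_n<-\delta|x|\}\subset\Omega$. If $x\in B_r$ and $x_n>\delta|x|+\gamma$, then $y=x-\gamma e_n$ satisfies $|y|\leq|x|$ and $y_n>\delta|y|$. Hence $|y|^2<2\rho y_n$, which means $x\in B_\rho((\rho+\gamma)e_n)$. Therefore \eqref{wedge} holds.

Fix $\tau\leq\min\{\delta r^2,1/(2j)\}$ so small that the flow of $\Omega$ is smooth on $[0,2\tau]$ and $\partial\Omega_\tau$ meets $B_{\sqrt\tau}$. This is possible because the smooth flow has bounded speed. By Theorem \ref{thm:merge},
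\begin{equation}\label{neck}
B_{\sqrt\tau}\subset E_h(\tau)\qquad\text{if }h\leq\tau\,.
\end{equation}

Pushing $\partial\Omega_\tau$ slightly outward inside $B_{\sqrt\tau}$, we obtain a smooth set $\Omega'$ with
\begin{equation*}
\Omega_\tau\subsetneq\Omega'\subset\Omega_\tau\cup B_{\sqrt\tau}\,.
\end{equation*}
Since $\partial\Omega_\tau$ is connected, the strong maximum principle gives $K_{\tau+t_1}\subset\Phi_{t_1}(\Omega')$ for some $0<t_1\leq\tau$. By (L1) there is a closed set $A\subset\Omega'$ with $K_{\tau+t_1}\subset\Phi_{t_1}(A)$. Consequently
\begin{equation}\label{contains}
K_{\tau+t}\subset\Phi_t(A)\qquad\text{for all }t\geq\tau\,.
\end{equation}

Choose $\sigma>0$ with $\overline{N_{2\sigma}(A)}\subset\Omega'$. The set $\overline{N_{2\sigma}(A)}\setminus B_{\sqrt\tau}$ is a closed subset of $\Omega_\tau$. By \eqref{inner} and \eqref{neck} we thus have $N_{2\sigma}(A)\subset E_h(\tau)$ for small $h$. Lemma \ref{lem:barrier} and \eqref{contains} now give the assertion. None of $r,\tau,A,\sigma$ depends on $\gamma$, and so neither does $h_*$.
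\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:outer}]
Choose distinct points $p_j\in\partial\Omega$ converging to a point $p_\infty$ different from all of them. Choose radii $\rho_j\leq2^{-j}$ with $\rho_j^2<2(n-1)t_0$, so small that the balls $B_{4\rho_j}(p_j)$ are pairwise disjoint and $B_{2\rho_j}(p_j+2\rho_j\nu(p_j))$ does not meet $\Omega$.

Let $h_j\downarrow0$ be such that Lemma \ref{lem:oneball} holds for $p_j,\rho_j,j$ with $h_*=h_j$. Only now do we choose the gaps, and we set
\begin{equation*}
\gamma_j=\min\big\{\rho_j/2,\ \delta\sqrt{h_{j+1}}\big\}\,,\qquad D_j=B_{\rho_j}\big(p_j+(\rho_j+\gamma_j)\nu(p_j)\big)\,.
\end{equation*}
These balls have the stated geometric properties, and $E_0\in\A$.

Fix $t>0$. If $h_{j+1}\leq h\leq h_j$, then $\gamma_j\leq\delta\sqrt h$, and Lemma \ref{lem:oneball} applies to the ball $D_j$. It follows that $K_t\subset E_h(t)$ for all sufficiently small $h$. Only finitely many of the balls survive until time $t$. By \eqref{inner}, each compact subset of $\Phi_t(D_j)$ lies in $E_h(t)$ for small $h$.

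For the opposite inclusion, write $\overline{E_0}$ as the disjoint union of $\overline{D_1},\dots,\overline{D_m}$ and the closed set $\overline\Omega\cup\bigcup_{j>m}\overline{D_j}$. Using (L2), and then (L1) as $m\to\infty$, we get
\begin{equation*}
\Phi_t(\overline{E_0})=K_t\cup\bigcup_j\Phi_t(\overline{D_j})\,.
\end{equation*}
By \eqref{inner}, applied to the complements, $E_h(t)$ lies in any given $\sigma$-neighborhood of this closed set for small $h$. This proves \eqref{limit}.
\end{proof}

\subsection{A conical singularity with a thin side}

From here on $n=3$, and $\delta$ is the constant of Theorem \ref{thm:merge}. Recall that $\Sigma$ is a self-shrinker if $\sqrt{-t}\,\Sigma$, $t<0$, moves by mean curvature. We use the following known results.
\begin{enumerate}
\item[(S1)] (Ketover \cite{Ke}; see also Ilmanen and White \cite{IW}.) For all large $g$ there is a connected, properly embedded self-shrinker $\Sigma_g\subset\R^3$ that is smoothly asymptotically conical and has two ends. It is invariant under the rotation by $2\pi/(g+1)$ about the $x_3$-axis and under the reflection in $\{x_3=0\}$. As $g\to\infty$, the surfaces $\Sigma_g$ converge on compact sets to the plane $\{x_3=0\}$ with multiplicity two.
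\item[(S2)] (Lee and Zhao \cite{LZ}; uniqueness of the tangent flow is due to Chodosh and Schulze \cite{CS}.) For every embedded asymptotically conical self-shrinker $\Sigma$ there is a smooth flow of closed embedded surfaces $M_t$, $0\leq t<T$, such that $(T-t)^{-1/2}M_t\to\Sigma$ locally smoothly, with multiplicity one, as $t\uparrow T$.
\end{enumerate}

\begin{lemma}\label{lem:cone}
There are $T,r>0$ and a set $\Omega\in\A$ with smooth connected boundary, whose flow is smooth on $[0,T)$, such that $|K_T\setminus\Omega_T|=0$ and
\begin{gather}
K_T\cap B_r\subset\{|x_3|\leq\delta|x|\}\,,\label{thin}\\
\{x_3=0,\ 0<|x|<r\}\subset\Omega_T\,.\label{disc}
\end{gather}
\end{lemma}

\begin{proof}
{\bf Step 1:} We locate the asymptotic cone $C$ of $\Sigma=\Sigma_g$ for large $g$. Let $S_0$ be the equator of the unit sphere and let $S_1=\{|x|=1,\ |x_3|\geq\delta\}$.

Put $\Lambda=9/\delta$. For $x\in S_1$ with $x_3>0$, the ball of radius $\Lambda$ centered at $x+(\Lambda-\frac\delta2)e_3$ lies in a fixed compact subset of $\{x_3\geq\delta/2\}$. For large $g$ this compact set misses $\Sigma$. After time $1$ the ball has radius $\sqrt{\Lambda^2-4}>\Lambda-\frac\delta2$, so it still contains $x$. By the avoidance principle $x\notin C$. By symmetry, $C\cap S_1=\emptyset$. We fix such a $g\geq2$.

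The link of $C$ consists of two disjoint simple closed curves. Each of them is invariant under the square of the rotation in (S1). Each of them therefore separates the poles, since otherwise Brouwer's theorem would give a third fixed point of this nontrivial rotation on the sphere. Hence the link divides the sphere into two polar caps and an annulus. The reflection exchanges the two closed caps, which are disjoint. It follows that $S_0$ lies in the open annulus, while $S_1$ lies in the open caps.

As $\eps\to0$, the surfaces $\sqrt\eps\,\Sigma$ converge to $C$ smoothly and with multiplicity one away from the origin. So there is a component $O$ of $\R^3\setminus\Sigma$ such that $\sqrt\eps\,O$ converges to the cone over the annulus. We can thus fix $\rho>0$ and $0<\eps<\rho^2/4$ with
\begin{equation}\label{sides}
\overline{N_\rho(S_0)}\subset\sqrt\eps\,O\,,\qquad\overline{N_\rho(S_1)}\cap\sqrt\eps\,\overline O=\emptyset\,.
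\end{equation}

{\bf Step 2:} Let $M_t$ be given by (S2). We keep only the connected component that forms the singularity. Let $\Omega$ be the component of $\R^3\setminus M_0$ for which $(T-t)^{-1/2}\Omega_t\to O$. By \eqref{sides} there is $r>0$ such that for $0<s<r$
\begin{equation*}
N_{\rho s}(sS_0)\subset\Omega_{T-\eps s^2}\,,\qquad N_{\rho s}(sS_1)\cap K_{T-\eps s^2}=\emptyset\,.
\end{equation*}
A ball of radius $\rho s$ survives for the time $\rho^2s^2/4>\eps s^2$. Hence $sS_0\subset\Omega_T$ and $sS_1\cap K_T=\emptyset$. This proves \eqref{thin} and \eqref{disc}.

{\bf Step 3:} Let $x\in K_T\setminus\Omega_T$. Comparison with spheres gives $\dist(x,M_t)\leq2\sqrt{T-t}$ for $t<T$. The Gaussian density at $(x,T)$ is therefore at least one, and Huisken's monotonicity formula \cite{Hu} yields
\begin{equation*}
\int_{M_t}\frac{1}{4\pi(T-t)}\,e^{-\frac{|y-x|^2}{4(T-t)}}\,d\mathcal H^2(y)\geq1\qquad\text{for }t<T\,.
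\end{equation*}
Integrating in $x$, we get $|K_T\setminus\Omega_T|\leq\sqrt{4\pi(T-t)}\,\mathcal H^2(M_0)$. We let $t\uparrow T$.
\end{proof}

Near the origin, $K_T$ is thus a thin membrane whose thickness vanishes at one point. Under the level set flow this membrane thickens.

\begin{lemma}\label{lem:heal}
For $\Omega$ as in Lemma \ref{lem:cone} there is $t_*>0$ such that the origin is an interior point of $K_{T+t}$ for all $0<t\leq t_*$.
\end{lemma}

\begin{proof}
By \eqref{disc}, the circle $\{x_3=0,\ |x|=r/2\}$ lies in $\Omega_{T+t}$ for $0\leq t\leq t_*$ if $t_*$ is small. Also by \eqref{disc}, and since $K_T$ is closed, there is a nonnegative function $f\in C_c^\infty(\{0<|x'|<r/2\})$, $f\not\equiv0$, with
\begin{equation*}
\{|x'|\leq r/2,\ |x_3|\leq f(x')\}\subset K_T\,.
\end{equation*}
For $\theta\in[-1,1]$, let $w_\theta$ be the smooth solution of graphical mean curvature flow in the disc $\{|x'|\leq r/2\}$, with zero boundary values and initial value $\theta f$. We decrease $t_*$, if necessary, so that all $w_\theta$ exist on $[0,t_*]$.

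The graph of $w_\theta(\cdot,t)$ lies in $K_{T+t}$ for $t\leq t_*$. Otherwise, by (L1), it would meet $\Phi_t(A)$ for some closed set $A$ disjoint from $K_T$. But $A$ misses the initial graph and its flow misses the boundary circle, so this contradicts (L3).

By the maximum principle $w_\theta$ depends continuously on $\theta$, and $w_{-1}=-w_1$. Therefore
\begin{equation*}
\{|x'|<r/2,\ |x_3|\leq w_1(x',t)\}\subset K_{T+t}\,.
\end{equation*}
For $t>0$ the strong maximum principle gives $w_1(\cdot,t)>0$ in the open disc.
\end{proof}

\subsection{Proof of Theorem \ref{thm:semigroup}}

Let $\Omega,T,r,t_*$ be as in Lemmas \ref{lem:cone} and \ref{lem:heal}, with $t_*\leq\delta r^2$.

{\bf Step 1:} Let $E_0$ be the set given by Proposition \ref{prop:outer} for $\Omega$ and $t_0=T/2$. Apply the same proposition to $\Omega^c$, and let $\tilde E_0\in\A$ be the complement of the resulting set. Both boundaries are smooth except at the point where the balls accumulate. Assertion (1) is \eqref{limit}, and up to null sets
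\begin{equation}\label{twoflows}
E(t)=K_t\,,\qquad\tilde E(t)=\Omega_t\qquad\text{for }t\geq T/2\,.
\end{equation}
By Lemma \ref{lem:cone} the two flows agree on $[T/2,T]$ and are smooth on $[T/2,T)$. Moreover, $E(T)$ is represented by the interior $F^0$ of $\overline{\Omega_T}$. This set belongs to $\A$ and satisfies $\Omega_T\subset F^0\subset K_T$.

{\bf Step 2:} Let $F_h$ be any discrete flow starting from $F^0$. By \eqref{thin}, the complement $(F^0)^c$ satisfies \eqref{wedge} for every $h$. Theorem \ref{thm:merge} gives
\begin{equation}\label{hole}
F_h(t)\cap B_{3\sqrt t}=\emptyset\qquad\text{for }h\leq t\leq t_*\,.
\end{equation}
Hence every flat flow $F(\cdot)$ starting from $E(T)$ satisfies $|F(t)\cap B_{3\sqrt t}|=0$ for $0<t\leq t_*$. On the other hand, $E(T+t)$ contains a neighborhood of the origin, by \eqref{twoflows} and Lemma \ref{lem:heal}. This proves (2).

{\bf Step 3:} By \eqref{inner}, each point of $\Omega_{T+t}=\Phi_t(\Omega_T)$ lies in $F_h(t)$ for small $h$. So \eqref{hole} shows that $\tilde E(T+t)$ misses $B_{3\sqrt t}$ as well. This completes the proof of (3).

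Finally, if $\Omega$ is unbounded, we replace $E_0$ and $\tilde E_0$ by their complements. These are bounded, and (1)--(3) are unaffected. \qed

\begin{remark}[Other forms of the semigroup property]
By (1), $E(\cdot)$ is the only flat flow starting from $E_0$. Assertion (2) therefore excludes three statements: that time shifts of flat flows are flat flows, that concatenations of flat flows are flat flows, and that there is a semigroup whose orbits are flat flows. Assertion (3) shows that the difficulty remains if one restarts only from smooth time slices, since such a slice does not determine the future of a minimizing movement.
\end{remark}

\begin{remark}[Smooth initial sets]
Both constructions use infinitely many scales, and for this reason the initial boundaries have one singular point. We do not know whether Theorems \ref{thm:plane} and \ref{thm:semigroup} have analogues for smooth initial sets in dimensions $n\geq3$. In the plane they do not, because smooth embedded closed curves do not fatten.
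\end{remark}

\begin{thebibliography}{99}

\bibitem{ATW} F.~Almgren, J.~E.~Taylor, and L.~Wang. Curvature-driven flows: a variational approach. \emph{SIAM J. Control Optim.}, 31:387--438, 1993.

\bibitem{CC} V.~Caselles and A.~Chambolle. Anisotropic curvature-driven flow of convex sets. \emph{Nonlinear Anal.}, 65:1547--1577, 2006.

\bibitem{Ch} A.~Chambolle. An algorithm for mean curvature motion. \emph{Interfaces Free Bound.}, 6:195--218, 2004.

\bibitem{CMP} A.~Chambolle, M.~Morini, and M.~Ponsiglione. Nonlocal curvature flows. \emph{Arch. Ration. Mech. Anal.}, 218:1263--1329, 2015.

\bibitem{CGG} Y.-G.~Chen, Y.~Giga, and S.~Goto. Uniqueness and existence of viscosity solutions of generalized mean curvature flow equations. \emph{J. Differential Geom.}, 33:749--786, 1991.

\bibitem{CS} O.~Chodosh and F.~Schulze. Uniqueness of asymptotically conical tangent flows. \emph{Duke Math. J.}, 170:3601--3657, 2021.

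\bibitem{CCS} M.~Colombo, G.~Crippa, and M.~Sorella. Anomalous dissipation and lack of selection in the Obukhov--Corrsin theory of scalar turbulence. \emph{Ann. PDE}, 9, 2023.

\bibitem{DGS} D.~De~Gennaro and S.~Stuvard. The Brakke-BV structure of flat flows. arXiv:2610.15511, 2026.

\bibitem{DG} E.~De~Giorgi. New problems on minimizing movements. In \emph{Boundary value problems for partial differential equations and applications}, pages 81--98. Masson, Paris, 1993.

\bibitem{DPL} G.~De~Philippis and T.~Laux. Implicit time discretization for the mean curvature flow of mean convex sets. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci. (5)}, 21:911--930, 2020.

\bibitem{EGI} T.~Eto, Y.~Giga, and K.~Ishii. An area-minimizing scheme for anisotropic mean-curvature flow. \emph{Adv. Differential Equations}, 17:1031--1084, 2012.

\bibitem{ES} L.~C.~Evans and J.~Spruck. Motion of level sets by mean curvature.~I. \emph{J. Differential Geom.}, 33:635--681, 1991.

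\bibitem{FJM} N.~Fusco, V.~Julin, and M.~Morini. Stationary sets and asymptotic behavior of the mean curvature flow with forcing in the plane. \emph{J. Geom. Anal.}, 32, 2022.

\bibitem{GH} M.~Gage and R.~S.~Hamilton. The heat equation shrinking convex plane curves. \emph{J. Differential Geom.}, 23:69--96, 1986.

\bibitem{Gr} M.~A.~Grayson. The heat equation shrinks embedded plane curves to round points. \emph{J. Differential Geom.}, 26:285--314, 1987.

\bibitem{HW} O.~Hershkovits and B.~White. Avoidance for set-theoretic solutions of mean-curvature-type flows. \emph{Comm. Anal. Geom.}, 31, 2023.

\bibitem{Hu} G.~Huisken. Asymptotic behavior for singularities of the mean curvature flow. \emph{J. Differential Geom.}, 31:285--299, 1990.

\bibitem{IW} T.~Ilmanen and B.~White. Fattening in mean curvature flow. arXiv:2406.18703, 2024.

\bibitem{Ke} D.~Ketover. Self-shrinkers whose asymptotic cones fatten. arXiv:2407.01240, 2024.

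\bibitem{LZ} T.-K.~Lee and X.~Zhao. Closed mean curvature flows with asymptotically conical singularities. arXiv:2405.15577, 2024.

\bibitem{LNRV} A.~Logioti, B.~Niethammer, M.~R\"oger, and J.~J.~L.~Vel\'azquez. Interface behavior for the solutions of a mass conserving free boundary problem modeling cell polarization. arXiv:2402.03034, 2024.

\bibitem{LS} S.~Luckhaus and T.~Sturzenhecker. Implicit time discretization for the mean curvature flow equation. \emph{Calc. Var. Partial Differential Equations}, 3:253--271, 1995.

\end{thebibliography}

\end{document}
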